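\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\mm}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Non-uniqueness for the semigeostrophic equations]{Non-uniqueness for the two-dimensional semigeostrophic equations with continuous density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
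\maketitle

\noindent{\bf Abstract}: We show that Yudovich's uniqueness theorem has no analogue for the two-dimensional semigeostrophic equations. There is a continuous initial density on the torus, as close to $1$ as we like, from which a continuum of weak solutions emanates. No force is applied, and all the solutions have a logarithmic modulus of continuity.

\medskip
\noindent{\bf Key Words:} Monge-Amp\`ere equation, semigeostrophic system, modulus of continuity, non-uniqueness.

\medskip
\noindent{\bf AMS Mathematics Subject Classification}: 35J96, 35Q86, 35A02.

\section{Introduction}

We consider the semigeostrophic system in dual variables on the torus $\T^2$:
\begin{equation}\label{SG}
\left\{\begin{aligned}
&\partial_t\rho+\dv\big(\rho\,J(Du-x)\big)=0,\\
&\det D^2u=\rho,\qquad u\text{ convex},\quad u-|x|^2/2\text{ periodic}.
\end{aligned}\right.
\end{equation}
Here $J(x_1,x_2)=(-x_2,x_1)$. For weak solutions, the first equation holds in distributions and the second in the sense of Alexandrov. We prove that weak solutions are not unique, even when $\rho$ is continuous and nearly constant.

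Global weak solutions go back to Benamou and Brenier \cite{BB}; see \cite{L,ACDF,F} for the periodic problem and the physical variables. Loeper \cite{L} proved local existence for Dini continuous densities and uniqueness among H\"older continuous solutions, and recorded the uniqueness of weak solutions as an open question. Feldman and Tudorascu \cite{FT} proved weak-strong uniqueness under uniform convexity.

Linearizing the determinant turns \eqref{SG} into the planar Euler equation with vorticity $\rho-1$. For that equation bounded vorticity gives a log-Lipschitz velocity, and uniqueness follows \cite{Y}. One is thus led to ask when $Du$ is log-Lipschitz. Let
$$w_F(r)=\sup\{|F(x)-F(y)|:|x-y|\le r\}$$
be the modulus of continuity of $F$. Jian and Wang \cite{JW} obtained the interior log-Lipschitz estimate when $w_{\log\rho}(r)\le c/|\log r|$ with $c$ small. Jian and Zhu \cite{JZ} carried it to the boundary under the natural boundary condition. The estimate fails for rougher densities \cite{W,JW}. These counterexamples are static, so they obstruct Yudovich's proof without deciding whether his theorem holds. Our main result decides this.

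\begin{Theorem}\label{main}
For every $\e_*>0$ there are $T>0$ and $\rho_0\in C(\T^2)$ such that \eqref{SG} has a continuum of weak solutions on $[0,T]$ with initial value $\rho_0$. All of them are continuous and satisfy
\begin{equation}\label{mod}
|\rho-1|\le\e_*,\qquad w_{\rho(t)}(r)\le C|\log r|^{-1/4}\quad(0<r<1/2,\ 0\le t\le T).
\end{equation}
Each is a uniform limit of smooth solutions that satisfy \eqref{mod}.
\end{Theorem}

The last assertion has the following consequence for classical solutions.

\begin{Corollary}
There are two sequences of smooth solutions $\rho_n^\pm$ satisfying \eqref{mod} such that $\|\rho_n^+(0)-\rho_n^-(0)\|_\infty\to0$, while for some fixed $t$ the difference $\rho_n^+(t)-\rho_n^-(t)$ does not tend to zero in distributions.
\end{Corollary}

We do not claim that the exponent $1/4$ is optimal, and the theorem says nothing about blow-up from smooth data.

For the Euler equation, non-uniqueness requires unbounded vorticity. It was proved with a force by Vishik \cite{V}, and unforced constructions appear in the recent preprints \cite{Ch,HQSZ,Co}. As in \cite{CP,HQSZ}, our solutions separate through a cascade that starts at infinitely small scales. We also use two other known ideas: the multiplicative growth of the Hessian through nested scales \cite{W,FJM}, and chains of echoes in a shear flow \cite{BM,DZ}.

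The mechanism is as follows. Nested layers of density make the Hessian at their center, written in Lagrangian coordinates, jump in a very short time between a very large number of nearly degenerate forms. We call this a \emph{clock}. A weak oscillatory density placed at the center, called a \emph{station}, multiplies one perturbation by $4$ at each jump. It then passes the result to a larger station, which runs on a slower clock.

Section 2 contains the basic estimates for nested densities. Clocks are built in Section 3 and stations in Section 4. In Section 5 we prove a comparison lemma and then Theorem \ref{main}.

\section{Basic properties}

All densities and potentials are even in $x$. We write $\{\phi,f\}=JD\phi\cdot Df$. Fix $p=100$, a large integer $k$ and a small $\kappa>0$. Let $L_0$ be a large even integer and $L_{n+1}=L_n^{200}$. The parameters of \emph{generation} $n$ are $L=L_n$ and
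\begin{equation}\label{par}
\begin{gathered}
\delta=L^{-10},\qquad \e=e^{-L^{20}},\qquad t_n=e^{-L^{3/2}},\qquad m=L_{n+3},\\
\Theta=e^{L^{1/4}},\qquad B=e^{L^{3/10}},\qquad A=e^{L^{1/3}}.
\end{gathered}
\end{equation}
We add the index $n$ when necessary, and set $T=t_0=t_{-1}=t_{-2}$. Constants $c,C>0$ do not depend on $n$ or $L_0$, and $o(1)$ refers to $L\to\infty$. Thus $L^C\ll\Theta$, $\Theta^C\ll B$ and $B^C\ll A^c$.

We use the local theory of \cite{L}: smooth positive data give a unique smooth solution, which persists as long as $D^2u$ is bounded and depends continuously on the data. A smooth source of mean zero may be added, with the same proof.

\subsection{Quadratic forms and X-rays}
We identify symmetric matrices with quadratic forms. The positive forms of determinant one are
$$q_z(x)=|x_2-zx_1|^2/\eta,\qquad z=\xi+i\eta,\quad\eta>0 .$$
For $G\in SL_2$, the map $q\mapsto G^tqG$ is an isometry of the hyperbolic distance $d$. On the boundary it is the action of $G^{-1}$ on slopes. Put $|Y|_z=|q_z^{-1/2}Yq_z^{-1/2}|$. Then
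$$|q_z|=e^{d(z,i)},\qquad |Y|_{z'}\le e^{d(z,z')}|Y|_z,\qquad e^{d(z,z')}\asymp|z-\bar z'|^2/(\eta\eta').$$
We call $q_z^{1/2}x$ the \emph{normalized coordinates}. Let $P_z$ be convolution with $\Gamma_z=\frac1{2\pi}\log|x_2-zx_1|$. It inverts $\cof q_z:D^2$.

For a slope $\vt$, let $e_\vt=(1,\vt)/\sqrt{1+\vt^2}$, $l_\vt=x\cdot e_\vt$, $s_\vt=x\cdot Je_\vt$ and $\partial_\vt=e_\vt\cdot D$. The X-ray $X_\vt f=\int f\,dl_\vt$ is a function of $s_\vt$. Let $\HH$ be the Hilbert transform and $\mu_z$ the harmonic measure of $z$. Since $\Gamma_z$ is harmonic in $z$, the Poisson formula gives
\begin{equation}\label{X}
DP_zf=\frac12\int(\HH X_\vt f)(s_\vt)\,Je_\vt\,d\mu_z(\vt).
\end{equation}
Uniformly in $z$ we therefore have
\begin{equation}\label{P}
\|DP_zf\|_{L^p(B_4)}\le C\sup_\vt\|X_\vt f\|_p,\qquad \|D^2P_zf\|_p\le C|q_z|\,\|f\|_p,
\end{equation}
the second being the Calder\'on-Zygmund inequality. For $f$ of mean zero supported in $B_5$, \eqref{X} also gives $-\int fP_zf=c\int\|X_\vt f\|^2_{\dot H^{-1/2}}d\mu_z\le C\|f\|^2_{H^{-1/2}}$. By duality,
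\begin{equation}\label{tr}
\|\psi\|^2_{H^{1/2}(B_4)/\R}\le C\int q_z^{-1}(D\psi)\,dx .
\end{equation}

\subsection{One block}
Let $\|g\|=\|g\|_2+\|g\|_p+\sup_\vt\|g\|_{L^p(ds_\vt;L^2(dl_\vt))}$. On a fixed bounded set this is equivalent to $\|g\|_p$. For $\nu\ge1$ let $\|g\|_{k,\nu}=\sum_{l\le k}\nu^{-l}\|D^lg\|$. A \emph{block} is a function $\om$ of mean zero, supported in $\{1/2<|x|<3\}$, such that $a=\nu^{2/p}\|\om\|_{k,\nu}$ is small for some $\nu$.

\begin{Lemma}\label{one}
For each block $\om$ and each $z$ there is a solution $\phi=\phi[z,\om]$ of $\det(q_z+D^2\phi)=1+\om$ in $\R^2$ with $|D^2\phi|_z\le Ca$ and the following properties.
\begin{enumerate}
\item Measuring Hessians by $|\cdot|_z$ and gradients only in $B_4$, we have
$$\|D^2\phi\|_{k,\nu}\le C\|\om\|_{k,\nu},\qquad \|D^l(\phi-P_z\om)\|_{k,\nu}\le Ca\|\om\|_{k,\nu}\quad(l=1,2).$$
\item If $f$ has mean zero and support in $B_3$, the decaying solution of $\cof(q_z+D^2\phi):D^2\psi=f$ satisfies $\|D(\psi-P_zf)\|_{L^p(B_4)}\le Ca\|f\|_p$. The same holds for an average of two such $\phi$.
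\item If $q_z\ge R^2$ on the support of $\om$, then $|D^2\phi(0)|_z\le C\|\om\|R^{-2}$.
\item $|D^l\phi|\le C|q_z|^C|x|^{-l-1/3}$ for $|x|\ge4$ and $l\le k+2$.
\end{enumerate}
The solution is smooth in $(z,\om)$, and the estimates may be differentiated. For Hessians, a derivative in $z$ along a hyperbolic unit vector costs a factor $C$. For the other quantities it costs at most $C|q_z|^C$.
\end{Lemma}

\begin{proof}
Let $\mathcal R=q_z^{-1/2}(D^2P_z)q_z^{-1/2}$. A triangular change of the variables $(l_\vt,s_\vt)$ turns $\mathcal R$ into the matrix of second Riesz transforms and multiplies the mixed norm by a constant. Riesz transforms are bounded on $L^p(L^2)$ \cite{Li}. So $\mathcal R$ and its $z$-derivatives are bounded for $\|\cdot\|$, uniformly in $z$.

With $\phi=P_zg$ the equation reads $g=\om-\det\mathcal Rg$. Since $\|gg'\|_{k,\nu}\le C\nu^{2/p}\|g\|_{k,\nu}\|g'\|_{k,\nu}$, it is solved by contraction. The Cauchy-Schwarz inequality in $l_\vt$ and the Sobolev inequality in $s_\vt$ give $\|X_\vt(gg')\|_p\le C\nu^{1/p}\|g\|_{1,\nu}\|g'\|$. With \eqref{P} this proves (1), and (2) is the linear version.

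For (3) use normalized coordinates. Interior estimates and the $L^2$ bound give $|D^2\phi|+R|D^3\phi|\le C\|\om\|/R$ in $B_{R/2}$. There $g$ is quadratic in $D^2\phi$, and globally $\|g\|_1\le C\|\om\|$. Hence $|\mathcal Rg(0)|\le C\|\om\|R^{-2}$.

Finally, in the same coordinates $\Delta\phi=\om-\frac12\dv(\cof D^2\phi\,D\phi)$, and $\om$ is a divergence. So the contraction also bounds $D\phi$ in $L^{3/2}$, and interior estimates give (4).
\end{proof}

\subsection{Nested blocks}
We consider smooth solutions of \eqref{SG} of the form
$$\rho(t,x)=1+\sum_j\om_j\big(t,M_j(t)^{-1}x/r_j\big),$$
with finitely many blocks. They are grouped, from the outside in, into generations $0,1,2,\dots$. Generation $n$ has at most $CL^{12}$ blocks, each with $\nu\le e^{L}$ and $r_j/r_{j-1}=\e$. Thus $r_j\ge e^{-L^{33}}$. \emph{Gap} $j$ is the annulus $\e^{-1/3}r_j\le|x|\le\e^{-2/3}r_j$.

Let $u_j(t)$ be the potential of the density with only the blocks before $j$, and let $H_j=D^2u_j(t,0)$. The \emph{frame} $M_j\in SL_2$ and the \emph{curve} $z_j$ seen by block $j$ are defined by
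$$\dot M_j=J(H_j-I)M_j,\qquad q_{z_j}=M_j^tH_jM_j .$$
The first frame is $I$. Write $M_{j+1}=M_jG_j$. We are free to choose $G_j(0)$. With our choices, frames and Hessians in generation $n$ will be bounded by $e^{CL^2}$. Put $\phi_j=\phi[z_j,\om_j]$.

\begin{Lemma}\label{nest}
We have $|D^2u-H_j|\le\e^c$ in gap $j$, and $|M_j^tD^2uM_j-q_{z_j}-D^2\phi_j|\le\e^c$ from gap $j$ to gap $j+1$. Moreover
\begin{equation}\label{rec}
\begin{gathered}
\partial_t\om_j+\{\phi_j+e_j,\om_j\}=0,\qquad Y_j=D^2\phi_j(0)+e_j',\\
\dot G_j=JY_jG_j,\qquad q_{z_{j+1}}=G_j^t(q_{z_j}+Y_j)G_j,
\end{gathered}
\end{equation}
where $\|De_j\|_{C^k}\le\e^c$ near the support of $\om_j$, and $|e_j'|+|\dot e_j'|\le\e^c$.
\end{Lemma}

\begin{proof}
Take $r_j$ as the unit of length. Add to $u_j$ the function $\phi_j\circ M_j^{-1}$, cut off at radius $\e^{-1/2}$. In that ball, interior estimates give $|D^2u_j-H_j|\le e^{CL^2}\e|x|$. By Lemma \ref{one}(4), the error in the determinant is $O(\e^c)$ in $C^{1/2}\cap\dot H^{-1}$. Here we use that cofactor matrices are divergence free.

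The energy inequality and Schauder estimates invert the linearized operator from this space to $\{Dv\in C^{1,1/2}\cap L^2\}$, with norm $e^{CL^2}$. The nonlinear term is $\frac12\dv(\cof D^2v\,Dv)$. So contraction gives $u_{j+1}$ with a correction $O(\e^c)$.

Now differentiate this fixed point in $t$. The bound for time derivatives is multiplied by at most $e^{CL^2}$ at each block, so it never exceeds $e^{CL^{14}}=\e^{-o(1)}$. Summing over the later blocks gives the Hessian estimates, and Schauder estimates at the scale $r_j$ give the bound for $e_j$. Finally, \eqref{rec} is \eqref{SG} written in the frame $M_j$, since $M^{-1}J=JM^t$.
\end{proof}

The \emph{model} is \eqref{rec} with $e_j=e_j'=0$. Each generation is designed by running the model on the curve that leaves the previous one.

\subsection{Layers}
Let $h$ be harmonic in the upper half-plane, with smooth boundary values on $\R\cup\{\infty\}$. Fix $a_0\in C_c^\infty(1,2)$ with $\int a_0\,dr/r=1$ and $\int a_0\,r\,dr=0$. A \emph{layer} of type $h$ is a block with $\nu=1$ and initial value $\delta\,a_0(|x|)\,h(x_2/x_1)$. Our types will lie in a fixed compact family. The \emph{depth} of a string of layers is $\delta$ times their number.

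By \eqref{P} and Lemma \ref{one}, $\|D\phi_j\|_{k,1}\le C\|\om_j\|_{k,1}$ whatever $z_j$ is. Hence, on all of $[0,T]$, a layer has $\|\om_j\|_{k,1}\le C\delta$ and $\|\partial_t\om_j\|_{k-1,1}\le C\delta^2$. Its support moves by $O(\delta)$, and
\begin{equation}\label{frozen}
G_j(t)=(I+O(\delta t))\,G_j(0).
\end{equation}

Put $\ell=x_2-zx_1$. Then $D^2P_z\om(0)=-\frac1{2\pi}\re(\ell^2\int\om\,\ell^{-2})$ and $dq_z=\eta^{-2}\re(-i\ell^2d\bar z)$. Comparing with the Poisson formula, we find that $q_{z_j}+Y_j$ is the form of the point
\begin{equation}\label{step}
z_j+\delta Z(z_j)+O(\delta^2\eta),\qquad Z=\eta^2(h_\xi+ih_\eta).
\end{equation}
The hyperbolic length of $Z$ is at most $Ce^{-d(z,i)}$.

Let $v=\dot z/\eta$. Suppose $|z_j|\le C$ and $G_j(0)$ acts by a real affine map. Differentiating in $t$, we see that one layer changes $v$ by
\begin{equation}\label{vel}
\delta\big[(DZ-\eta h_\eta)v\pm2iZ/\eta\big]+O(\delta^2+\delta t)(1+|v|).
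\end{equation}
The term $\pm2iZ/\eta$ comes from $\dot G_j$, and its sign is fixed.

The same transport estimate for differences shows that the outgoing curve depends on the incoming one with Lipschitz constant $e^{CL^2}$, up to an error $\e^c$. Consequently,
\begin{equation}\label{stab}
\begin{gathered}
\text{if the curves entering a generation agree within }\e^c\text{ on }[0,T'],\\
\text{then all its curves and frames agree within }\e^{c/2}\text{ on }[0,T'].
\end{gathered}
\end{equation}

\section{Clocks}

Generation $n\ge1$ consists of three strings of layers: a \emph{trunk}, a \emph{folding} and a \emph{carrier}. For $n\ge2$ they are followed by the station $S_{n-1}$. Thus $S_n$, which runs on the clock of generation $n$, is the last block of generation $n+1$.

In this section we need only three facts about a station. It is supported in a small neighborhood of $\pm(0,1)$, it has $|D^2\phi|\le1$, and it has $\|\partial_t\om\|\le1$. The arguments apply to the model and to every \emph{faithful} solution. By this we mean one whose curves in each generation $n$ are within $\e^c$ of the designed ones on $[0,t_{n-2}]$.

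The \emph{clock frame} $\hat M_n$ is the frame that leaves generation $n$, normalized to agree at $t=0$ with the frame at the end of the carrier. In the design, the frame of $S_n$ is normalized to agree with $\hat M_n$ at $t=t_n$.

\begin{Proposition}\label{clock}
The layers can be chosen so that the curve $z$ seen by $S_n$ has the following properties. There are a number $\lambda$ with $\log\lambda\asymp L$, a time $t^*\le t_{n-1}$, a set $\mathcal E$ with $|\mathcal E|\le A^{-1/2}$, and a function $\theta$ with $\theta(0)=0$, $\theta=o(1)$ and $\dot\theta\le A^C/\lambda$, such that:
\begin{enumerate}
\item Both for $t\le t^*$ and for $t\notin\mathcal E$, we have $|z|\le C$ and $|z-\theta|\le C\eta+A^C/\lambda$. For $t\notin\mathcal E$ we have $|q_z|\le A^C\lambda$.
\item There are $2m$ successive intervals in $[t_n,t^*]$, of length at least $\Theta^{-C}$, on which $|z-\theta_j|\le A^C/\lambda$. The numbers $0>\theta_1>\dots>\theta_{2m}>\theta(t^*)$ are $\Theta^{-C}$-separated.
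\item There is $\mm_0\ge\Theta^{-C}$ such that, if $|\theta(t)-\theta_1|\le1/A$, then
$$\int_0^t\partial_1^2\Gamma_{z(s)}\,ds=\mm_0\big(\partial_1^2\Gamma_i+o(1)\big)\quad\text{in }C^{k+1}\text{ near }(0,1).$$
\item Let $G^0$ be the constant matrix that passes from the coordinates at the end of carrier $n+1$ to those of $S_n$. Let $\theta'$ be one of the slopes in (2) for generation $n+1$. Then $G^0e_{\theta'}$ has slope $O(A^C/\lambda)$, and both $|G^0e_{\theta'}|^2$ and $|G^0|^2$ equal $\lambda_{n+1}$ up to a factor $\Theta_{n+1}^C$.
\end{enumerate}
\end{Proposition}

\subsection{The basic layer}
The harmonic function with boundary values $\frac\pi2 1_{\{|\vt|>1\}}$ has $\eta h_\eta=\eta\re(1-z^2)^{-1}$. Since $|1-z^2|\ge2\eta$, this is at most $1/2$. The maximum is attained only at $i$ and is nondegenerate, and the upper limit at the boundary is $1/4$.

Average $h$ smoothly over dilations near the identity, symmetrically in the logarithm. We get a smooth type $h_*$, even in $\xi$, which vanishes on $|\vt|\le1/2$. It satisfies
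\begin{equation}\label{lyap}
\eta\,\partial_\eta h_*\le c_*-c\min(1,|z-i|^2),\qquad Z-c_*z=O(|z-i|^2),
\end{equation}
where $c_*=\partial_\eta h_*(i)$. The second relation follows from
\begin{equation}\label{DZ}
DZ-\eta h_\eta=\eta\big[\mathrm{diag}(-g,g)+O(\xi)\big],\qquad g=\partial_\eta(\eta h_\eta),
\end{equation}
because $g(i)=0$. Note also that $g(0)>0$.

Fix a small $y_0$ and then a large $V$. We show by induction that the curve entering generation $n\ge1$ satisfies:
\begin{itemize}
\item[(H1)] On $[0,t_{n-1}]$ it is a descending ray: $z(0)=iy_0+O(\e^c)$, $-\im v\ge V$ and $|\re v|\le|\im v|/100$. Also $|v|+|q_z|\le\exp(CL_{n-1}^2)$.
\item[(H2)] If $n\ge2$, then $\eta(t_{n-1})\le\exp(-cL_{n-1}^2)$, and $z([t_{n-1},T])$ has hyperbolic diameter at most $CL_{n-1}^{3/2}$.
\end{itemize}

Generation $0$ is a string of type $h_*$ of large fixed depth. After each layer a real affine map returns $z(0)$ to $i$. The curve stays within $o(1)$ of $i$, and by \eqref{vel} and \eqref{DZ} each layer adds $\pm2c_*\delta(1+o(1))$ to $v$. After an isometry, (H1) holds for $n=1$, with a factor $2$ to spare in the first two inequalities for $v$. This margin absorbs the relative losses $O(\delta L^2+t_{n-1}L^2)$ below, which are summable in $n$.

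\subsection{Proof of Proposition \ref{clock}}
In Steps 1--3 we take $t\le t_{n-1}$. The motion of the frames in \eqref{frozen} is then smaller than any power of $1/L$.

\subsubsection{Step 1: the trunk}
Take a string of type $h_*$ and depth $L^2$. After each layer return $z(0)$ to $iy_0$ by a real affine map. Up to $O(\delta^2)$ this map is the dilation by $e^{-c_0\delta}$, where $c_0=y_0\partial_\eta h_*(iy_0)$.

On a descending ray $|\xi|\le y_0/100$. So \eqref{vel} and \eqref{DZ} show that the curve remains a descending ray, and that $|v|$ grows with depth at a rate comparable to $\eta$. Therefore $\eta(t)$ falls below $y_0/2$ at a depth between $c\log(1/t)-CL_{n-1}^2$ and $C\log(1/t)$. From then on it decays at the rate $c_0$, up to a bounded factor.

At the end of the trunk, for $t_n\le t\le t_{n-1}$, we thus have
\begin{equation}\label{ray}
c\log\tfrac1t-CL_{n-1}^2\le\log\eta(t)+c_0L^2\le C\log\tfrac1t,\qquad |v(t)|\le\Theta t^{-C}.
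\end{equation}
Let $z_a=z(1/\Theta)$. By \eqref{ray}, the unit arc of the ray that ends at $z_a$ is traversed at times at least $\Theta^{-C}$, and with speed at most $\Theta^C$.

\subsubsection{Step 2: the folding}
Normalize $z_a=i$. Pass to a frame centered at a fixed point $z_b$ close to the boundary point $1$, in which that boundary point becomes $\infty$. In this frame the whole ray lies in $|z|\le\varrho_0/2$, where $\varrho_0$ is as small as we like.

We use only types supported in $|\vt|\ge1$. They have arbitrary harmonic jets at any given point. Indeed, a relation among the jets would give a combination of derivatives of the Poisson kernel that vanishes on an arc, hence everywhere. By \eqref{step}, layers follow the corresponding flows with error $o(1)$ in bounded depth. First use them to move $z_a$ to $z_b=i$.

Next write $z=i+\varrho\,i(a+ia')$ with $\varrho$ small and fixed. As $\varrho\to0$, the available flows approximate those of all homogeneous harmonic polynomial Hamiltonians in $(a,a')$. Degrees one and two generate the area-preserving affine maps. Conjugating by diagonal matrices, we also approximate the Hamiltonians $a^l$. Thus bounded depth realizes, within $1/10$ on the square $[-1,1]^2$, a map
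$$(a,a')\mapsto(F(a)-a',a),$$
where the polynomial $F$ has $F(\pm1/2)=-3$ and $F(0)=3$.

An arc that crosses the square from $a=-1$ to $a=1$ contains two disjoint subarcs whose images cross it again. This survives time-dependent errors of size $1/10$. After one affine map, our arc contains such a crossing. After $C\log L$ iterations we have $10m$ disjoint time intervals, each giving a crossing.

Finally apply, for depth $C\log L$, a field that equals $(a,-a')+O(\varrho(a^2+a'^2))$. Each interval still contains a crossing whose orbits stayed in the square. Its point with final value $a=0$ is within $L^{-4}$ of $i$, because $a$ is expanded and $a'$ is contracted. Its endpoint $a=-1$ has $\eta=1-\varrho$. The speed is still at most $\Theta^C$. So there are more than $2m+2$ pairs of alternating time intervals, of length at least $\Theta^{-C}$, of two kinds:
$$\text{\emph{active}: }|z-i|\le L^{-3},\qquad\text{\emph{idle}: }\eta\le1-\varrho/2,\ |z-i|\le C\varrho .$$
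The total depth used is $C\log L$, and the fields decay like $e^{-d(z,i)}$. Hence at every time
\begin{equation}\label{alt}
|z|\le\varrho_0\qquad\text{or}\qquad d(z,i)\le C\log L .
\end{equation}

\subsubsection{Step 3: the carrier}
Take layers of type $h_*$, each followed by the dilation $e^{-c_*\delta}$. The depth $d_*\in[L/2,L]$ is chosen below, and $\lambda=e^{c_*d_*}$. At each fixed time the point follows the field $Z-c_*z$.

By \eqref{lyap}, active points stay within $2L^{-3}$ of $i$, and idle points reach $\eta\le1/2$ in bounded depth. Once $\eta\le1/2$, the height decreases exponentially. Since $Z$ is bounded, $|z|\le C$ after depth $C\log L$.

Let $\Pi(t)$ be the product of the $G_j$ of the carrier. Put $\mathbf a=\Pi^{-1}(1,0)$ and let $\theta(t)$ be its slope. By \eqref{frozen}, $|\theta|\le Ct$ and $\mathbf a_1^2\asymp\lambda$. We have $|Z|\le C\eta^2$. So once $\eta\le1/2$, both $\eta$ and $|z-\theta|$ decay at the rate $c_*$, up to bounded factors. At the end of the carrier we obtain
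\begin{equation}\label{cone}
|z-\theta|\le C\eta+L^C/\lambda,\qquad \eta\ge L^{-C}\eta_{\rm in}/\lambda,
\end{equation}
where ``in'' refers to the entrance. At idle times $\eta\le C/\lambda$.

The definition of the frames gives $\dot\Pi=\Pi Jq_z-Jq_{\rm in}\Pi$. Therefore
$$\dot\theta=-|z-\theta|^2/\eta+q_{\rm in}(1,0)/\mathbf a_1^2 .$$
In the second case of \eqref{alt} this yields
\begin{equation}\label{mono}
\eta-L^C/\lambda\le-\dot\theta\le C\eta+L^C/\lambda .
\end{equation}
In the first case, Lemma \ref{one}(3) shows that the layer at depth $d$ moves the slope with speed at most $C\delta|z-\theta|^2\le C\delta e^{-2c_*d}$. So $|\dot\theta|\le C/\lambda$, and \eqref{mono} holds again. Thus $\theta$ is almost constant on each idle interval and drops by at least $\Theta^{-C}$ on each active one.

Now fix a time $t'$ in an idle interval that follows an active one. This idle interval will be the first one in (2). Let $\mm_0(d)$ be the measure of the times $t\le t'$ with $\eta>1/2$ at depth $d$. It is nonincreasing and lies in $[\Theta^{-C},1]$. So we can choose $d_*$ with
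$$\mm_0(d_*-L^{1/3})\le(1+L^{-1/3})\,\mm_0(d_*+L^{1/3}).$$
At these depths $\eta\le1+o(1)$. By \eqref{lyap}, a point at a fixed distance from $i$ then falls below $\eta=1/2$ within bounded depth. Put $\mm_0=\mm_0(d_*)$. Outside a set of measure $o(\mm_0)$, every $t\le t'$ therefore has $z=i+o(1)$ or $\eta\le A^{-c}$.

Near $(0,1)$ all derivatives of $\partial_1^2\Gamma_z$ are $O(|z|^2)$, and $|\theta|\le C\mm_0$ on $[0,t']$ by \eqref{mono}. This gives the formula in (3) for $t=t'$. The lower bound in \eqref{mono} extends it to the other times in (3).

\subsubsection{Step 4: late times}
Let $n\ge2$ and $t\ge t_{n-1}$. Put
\begin{equation}\label{Xi}
\Xi=\exp(CL_{n-1}^{3/2}),\qquad \varkappa=\exp(-cL_{n-1}^2).
\end{equation}
Work in the frame $\hat M_{n-1}$, where the entering form is bounded by $\Xi$.

By (H2), at time $t_{n-1}$ every layer of generation $n$ sees a point with $|z|\le1/4$ and $\eta\le\varkappa$. Its support avoids these slopes. Hence in our frame
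\begin{equation}\label{thin}
\text{layer $j$ lies in $\{\Xi^{-1}R_j\le|x|\le\Xi R_j\}$ and has area at most $\varkappa^cR_j^2$}
\end{equation}
for some $R_j$. Suppose its frame has moved by at most $\varkappa^c$ relative to $\hat M_{n-1}$ since time $t_{n-1}$. Then \eqref{thin} persists, since the support moves by only $O(\delta)$ in its own frame. By Lemma \ref{one}(3), the layer then changes the Hessian by at most $\Xi^C\varkappa^c$.

Induction over the layers shows that \eqref{thin} holds on $[t_{n-1},T]$. It also shows that on this interval all layers of generation $n$ together change the form, and the motion of the frames, by $O(\varkappa^c)$.

\subsubsection{Step 5: the station $S_{n-1}$}
Let $\zeta$ be the center of its frame, in the coordinates at the end of carrier $n$. By \eqref{ray} for generation $n-1$, the point $z(t_{n-1})$ enters generation $n$ higher than this center by a factor $\exp(cL_{n-1}^{3/2})$. The two points are at distance at most $\log\Xi$ from each other, and much farther from the centers of all the frames of the layers. So their height ratio changes only by a bounded factor. Moreover
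$$\im\zeta\ge\Theta^{-C}/\lambda,\qquad|\zeta-\theta(t_{n-1})|\le C/\lambda .$$

Let $\mathcal D(t)=\int_t^{t_{n-1}}|\dot\theta|$. By \eqref{cone} and \eqref{mono},
\begin{equation}\label{Dz}
\mathcal D(t)\le\Theta^C|z(t)-\bar\zeta| .
\end{equation}
We claim that $|z(t)-\bar\zeta|\ge\lambda_{n-1}\im\zeta$ for all $t\le t_{n-1}$. Before the arc of Step 1 this follows from \eqref{Dz}, since $\mathcal D\ge\Theta^{-C}$. At later times, the monotonicity of the ray and \eqref{cone} give $\eta(t)\ge L^{-C}\eta(t_{n-1})$, which suffices.

Seen from $\zeta$, the set $\{|z-\bar\zeta|\ge\lambda_{n-1}\im\zeta\}$ has spherical diameter $C/\lambda_{n-1}$. It contains $z(t_{n-1})$, which is $O(\Theta_{n-1}^C/\lambda_{n-1})$ in the frame of $S_{n-1}$. Hence
\begin{equation}\label{early}
S_{n-1}\text{ sees a point with }|z|\le\Theta_{n-1}^C/\lambda_{n-1}\quad\text{for all }t\le t_{n-1}.
\end{equation}
The same set contains the slopes of the idle intervals, which gives (4) for generation $n-1$.

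We next estimate the effect of the station on the curve. Let $\hat z$ be the outgoing curve in the clock frame. By \eqref{early} and Lemma \ref{one}(3), $|Y|_z\le C\eta\im\zeta/|z-\bar\zeta|^2$. Use the frame centered at $\re\zeta+i\mathcal D(t)$. By \eqref{Dz}, in this frame $|Y(s)|\le\Theta^C/(\lambda\mathcal D(t))$ for all $s\le t$. In particular $|\hat z-z|\le\Theta^C/\lambda$ up to the start $t^*$ of the last active interval.

For the remaining times put
$$\mathcal E=[0,1/A]\cup\{t\le t_{n-1}:\eta\ge A(\mathcal D+1/\lambda)\}.$$
By \eqref{mono}, $|\mathcal E|\le CL/A$. For $t\notin\mathcal E$, \eqref{ray} and \eqref{cone} give $\eta\ge A^{-C}/\lambda$. There are two cases.
\begin{itemize}
\item If $\mathcal D\ge A^3/\lambda$, the bound for $Y$ gives $|\hat z-z|\le A^C/\lambda$ and $\hat\eta\asymp\eta$.
\item If $\mathcal D<A^3/\lambda$ or $t\ge t_{n-1}$, then $d(z,\zeta)\le C\log A$. The same holds for $\hat z$, because $Y$ is bounded in the frame of the station.
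\end{itemize}
Extend $\theta$ as a constant after $t_{n-1}$. We have shown that $\hat z$ satisfies (1)--(3).

\subsubsection{Step 6: the next generation}
Let generation $n+1$ start in the frame that agrees at $t=0$ with the end of the trunk. Put $\eta_a=\im z_a$. For $t\le t_n$, \eqref{ray} gives $\eta(t)/\eta_a\ge\exp(cL^{3/2})$. The frames of the folding, the carrier and $S_{n-1}$ are centered within distance $CL$ of $z_a$.

By Lemma \ref{one}(3), each of these blocks has $|Y(s)|_{z(s)}\le e^{CL}\eta_a/\eta(s)$, with the corresponding bound for the time derivative. Thus $|Y(s)|_{z(t)}\le e^{CL}\eta_a/\eta(t)$ for $s\le t\le t_n$. These blocks therefore change the position and velocity of the ray by a relative amount $\exp(-cL^{3/2})$. After recentering, this gives (H1).

The same blocks move $z_a$ by at most $CL$. So (H2) follows from \eqref{ray} and Step 4.

Finally, by Step 4 for generation $n+1$, the station $S_n$ sees $\hat z$ for $t\ge t_n$, up to an error $e^{-cL^2}$. For $t\le t_n$ we use \eqref{early}. This completes the proof. \qed

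\section{Stations}

Fix $n\ge1$ and let $z$ be the curve in Proposition \ref{clock}. All parameters are those of generation $n$. We write $P=P_{z(t)}$. Errors $O(\e^c)$ in the curve, the frame or the equation do not affect the estimates of this section, and we omit them.

\subsection{Wires}
Let $d\mm=dt\,d\mu_{z(t)}(\vt)$, and put
$$J_j^0=\{|\vt-\theta_j|\le1/(AN)\},\qquad J_j=\{|\vt-\theta_j|\le A/N\}.$$
Consider $N=\lambda A^{-2l}$ with $L^{0.65}\le l\le2L^{0.65}$, so that $N=\lambda^{1-o(1)}$. The masses of $[0,t^*]\times J_j^0$ and $[0,t^*]\times J_j$ lie in $[\Theta^{-C},1]$. For each $j$, their ratio can therefore exceed $1+L^{-1/3}$ for at most $CL^{7/12}$ values of $l$. Choose $l$ that is good for $j=1$ and for at least half of all $j$. Keep $m$ good slopes, including the first, and relabel them.

Let $I_j$ be the smallest interval containing all times with $|\theta-\theta_j|\le N^{-1/6}$, and let $\tau_j$ be its right endpoint. These intervals are disjoint and ordered. By Proposition \ref{clock}(1), away from $\theta$ the Poisson kernel is at most $C/|\vt-\theta|$. Hence
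\begin{equation}\label{caus}
\mm\{t\notin I_j,\ |\vt-\theta_j|\le N^{-1/2}\}\le
\begin{cases}CN^{-1/3}&\text{on }[0,\tau_m],\\ CA^{-1/2}&\text{on }[0,T].\end{cases}
\end{equation}
Put $\mm_j=\mm(I_j\times J^0_j)$. Then $\mm_j\ge\Theta^{-C}$ and
\begin{equation}\label{atom}
\mm\big(I_j\times(J_j\setminus J_j^0)\big)\le2L^{-1/3}\mm_j .
\end{equation}

Let $b\ge\Theta^{-C}$ be the square of the smallest gap between the slopes. Fix a bump function $\alpha\ge0$ and define
$$\beta_j(s)=\alpha\Big(\frac{s-s_{\theta_j}(0,1)}b\Big)\cos(Ns^{d_j}+\varphi_j),\qquad g_j(s)=N^{-1}\beta_j'(|s|).$$
Here $d_j$ is alternately $2$ and $3$, and $\varphi_j$ is chosen so that $\int\beta_j=0$. We have $\int\beta_j\HH g_j\asymp b$.

For $1\le j<m$, the $j$-th \emph{wire} $\om^j$ is the even extension of $\epsilon_j\beta_j(s_{\theta_j})\beta_{j+1}(s_{\theta_{j+1}})$. For odd $v$,
\begin{equation}\label{rank}
X_{\theta_{j+1}}\big[v(s_{\theta_j})\,\partial_{\theta_j}\om^j\big]=\pm\epsilon_jN\Big(\int v\beta_j\Big)g_{j+1}.
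\end{equation}
With the same sign, choose $\epsilon_j$ so that $\pm\frac12\epsilon_jN\mm_j\int\beta_j\HH g_j=4$. Then $|\epsilon_j|\le\Theta^C/N$. Put $\om^w=\sum\om^j$.

The next lemma says that a wire connects its own two slopes and no others.

\begin{Lemma}\label{inert}
Let $d$ be the angular distance from $(\vt,\vt')$ to the nearer of $(\theta_j,\theta_{j+1})$ and $(\theta_{j+1},\theta_j)$. If $\|a\|_{C^1}\le1$, then
$$|X_\vt(a\om^j)|\le\Theta^CN^{-4/3},\qquad
\big\|X_\vt[a\,v(s_{\vt'})D\om^j]\big\|_p\le\Theta^C(1+Nd)^{-1/(2p)}\|v\|_p .$$
\end{Lemma}

\begin{proof}
We use van der Corput's lemma in the following form \cite{SW}. If $F$ is a real polynomial of degree at most $l$ and $\chi$ is supported in $[-4,4]$, then $|\int\chi e^{iF}|\le C\|\chi\|_{C^1}\|F\|^{-1/l}$, where $\|F\|$ is the largest modulus of a nonconstant coefficient.

The wire is a sum of terms $\chi e^{\pm iNF}$ with $F=\sigma^2\pm\varsigma^3$, where $\sigma,\varsigma$ are its two coordinates. Let $\sigma_1,\varsigma_1$ be their derivatives along $e_\vt$, and $\sigma_2,\varsigma_2$ those along $e_{\vt'}$. Then $|\sigma_l|+|\varsigma_l|\ge\Theta^{-C}$ for $l=1,2$. This gives the first estimate.

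For the second, let $Kv=X_\vt[v(s_{\vt'})\chi e^{iNF}]$. The quantity $\|K^*u\|_2^2$ is an integral over $x$ and $h$ with phase $N(F(x)-F(x+he_{\vt'}))$. Its two factors of $u$ are constant along $e_\vt$, so we integrate in that direction first. The quadratic and linear coefficients of the phase are, up to sign,
$$3Nh\varsigma_1^2\varsigma_2\qquad\text{and}\qquad Nh\big(2\sigma_1\sigma_2+O(\varsigma_1\varsigma_2)\big).$$
We may also exchange $K$ and $K^*$. Hence $\|K\|_{2\to2}\le C\|\chi\|_{C^1}(NE)^{-1/4}$, where
$$E=|\varsigma_1\varsigma_2|\max(|\varsigma_1|,|\varsigma_2|)+\big(|\sigma_1\sigma_2|-C|\varsigma_1\varsigma_2|\big)_+ .$$
We have $E\ge\Theta^{-C}(|\sigma_1\sigma_2|+|\varsigma_1\varsigma_2|)\ge\Theta^{-C}d$. Interpolate with the trivial bound in $L^\infty$.
\end{proof}

\subsection{The linear equation}
By \eqref{X},
$$\LL f:=-\{Pf,\om^w\}=\frac12\int(\HH X_\vt f)(s_\vt)\,\partial_\vt\om^w\,d\mu_z .$$
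This operator has norm at most $\Theta^C$ on $L^p(B_3)$. Put $\KK f=\int_0^t\LL f$.

The \emph{seed} $f_*$ is the even extension of $g_1(s_{\theta_1})\gamma_0(l_{\theta_1})$, where $\gamma_0$ is a narrow bump of integral one. The amplitudes of $f$ are
$$y^j(f)=\int\beta_j\HH X_{\theta_j}f(\tau_j)\Big/\int\beta_j\HH g_j .$$
A \emph{weight} is a sequence with $W_1=1$ and $1\le W_{j+1}/W_j\le2$. We set $W(t)=W_j$ on $(\tau_{j-1},\tau_j]$ and $W(t)=W_m$ afterwards. With $v=\HH X_\vt f(t)$, define
$$\|f\|_\sharp=\max_j\frac{\sup_{I_j\times J_j^0}\|v\|_p+L^{-1/6}\sup_{I_j\times J_j}\|v\|_p}{b^{1/p}W_j}
+B\int_{\rm rest}\frac{\|v\|_p}{W}\,d\mm .$$
Here ``rest'' is the complement of $\bigcup I_j\times J_j$. Clearly
\begin{equation}\label{crude}
\|f\|_\sharp\le B^2\sup\|f\|_p/W,\qquad \sup\|\KK f\|_p/W\le\Theta^C\|f\|_\sharp .
\end{equation}

\begin{Lemma}\label{lin}
The operator $\KK$ is bounded for $\|\cdot\|_\sharp$, also if a factor bounded in $C^1$ is inserted in the wires. Suppose $f=\sigma f_*+F+\KK f$ on $[0,\tau_l]$, or on any longer interval if $l=m$. Then
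\begin{equation}\label{two}
|\sigma|+\|f\|_\sharp\le C\big(|y^l(f)|/W_l+\|F\|_\sharp\big).
\end{equation}
On $I_l\times J^0_l$ we have $\|v-y^l\HH g_l\|_p\le Cb^{1/p}W_l(\|F\|_\sharp+o(1)\|f\|_\sharp)$.
\end{Lemma}

\begin{proof}
By Lemma \ref{inert} and \eqref{caus}, the integral over the rest in $\|\KK f\|_\sharp$ is $o(\|f\|_\sharp)$.

Now consider $X_\vt\KK f$ on $I_{j+1}\times J_{j+1}$. The rest contributes a relative amount $\Theta^C/B$. By Lemma \ref{inert}, all other contributions are $O(A^{-c})$, except that of $I_j\times J_j$ through wire $j$. Wire $j+1$ does not contribute, because $I_{j+2}$ is later.

For the remaining term use the coordinates $(s_{\vt'},s_\vt)$. Its kernel is bounded by $C|\epsilon_j|N$ and supported in two squares of side $Cb$, so its norm is at most $C/\mm_j$. On $J_j^0\times J^0_{j+1}$ it differs from \eqref{rank} by $\Theta^C/A$. With \eqref{atom}, this proves the boundedness.

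Let $a_j$ be the mean of $\int v\beta_j/\int\beta_j\HH g_j$ over $I_j\times J_j^0$. We have also shown that
$$v=4a_j\HH g_{j+1}+O(b^{1/p}W_jE)\quad\text{on }I_{j+1}\times J_{j+1}^0,$$
where $E=\|F\|_\sharp+o(1)(\|f\|_\sharp+|\sigma|)$. Likewise $v=\sigma\HH g_1+O(b^{1/p}E)$ on $I_1\times J^0_1$. Thus $a_{j+1}=4a_j+O(W_jE)$ and $y^j=a_j+O(W_jE)$.

Solving backward from $j=l$ gives $|a_j|\le CW_j(|y^l|/W_l+E)$. The terms with the factor $L^{-1/6}$ are $O(E)$. We absorb the $o(1)$ terms and obtain \eqref{two}.
\end{proof}

\subsection{The nonlinear equation}
Fix a narrow odd function $\gamma\ne0$ with $l\gamma(l)\ge0$. Let $\om^{\rm in}$ and $\om^{\rm out}$ be the even extensions of $N^{-1.1}\beta_j(s_{\theta_j})\gamma(l_{\theta_j})$ for $j=1$ and $j=m$. They will convert smooth fields into amplitudes and back. Put
$$\om^a=\om^{\rm in}+\om^{\rm out},\qquad \om^c(t)=\int_{\tau_1}^t\LL\om^a\,ds .$$
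The \emph{station} $S_n$ is the block with initial value
$$\om^w+\om^a+\om^c(0)+\sigma_nf_*,$$
where the seed amplitude $\sigma_n$ is free. Its \emph{output} is $y_n=y^m(\om)$, computed in the designed frame. So $y_n$ is a fixed linear functional of $\rho(\tau_m)$.

Let $\nu=N^{1+\kappa}$. We call the station \emph{tame} if on $[0,T]$
\begin{equation}\label{tame}
\|\om-\om^w\|_p\le N^{-1.09},\qquad\|\om\|_{k,\nu}\le N^{-1+\kappa}.
\end{equation}
A solution is tame if all its stations are. By Lemmas \ref{one} and \ref{inert}, a tame station has $\|D\phi\|_{L^p(B_4)}\le CN^{-1.09}$. By interpolation, in $B_3$,
\begin{equation}\label{small}
N|D\phi|+|D^2\phi|+|D(\om-\om^w)|\le N^{-0.05}.
\end{equation}

\begin{Lemma}\label{strict}
If a station is tame and $|y_n|\le N^{-1.1}$, then both inequalities \eqref{tame} are strict. This remains true with a source of size $N^{-1.1+o(1)}$ in $\|\cdot\|_{k,\nu}$.

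If $|y_n|\le N^{-2}$ and there is no source, then for $a$ bounded in $C^k$,
\begin{equation}\label{quiet}
\int_{t\le\tau_m}\|\partial_s^lX_\vt(a(\om-\om^a))\|_p\,d\mm\le N^{l-1.1-c},\qquad l=0,1 .
\end{equation}
For $l=0$, the integral over $t\le T$ is at most $A^{-c}N^{-1.1}$.
\end{Lemma}

\begin{proof}
By \eqref{small}, $f=\om-\om^w$ solves $\partial_tf=\LL f+O(N^{-1.14})$ in $L^p$. Lemma \ref{lin} with $W=1$ gives $|\sigma_n|+\|f\|_p\le N^{-1.1+o(1)}$.

For the high norm, the commutator estimate gives
$$\frac d{dt}\|D^k\om\|_p\le C\|D^2\phi\|_\infty\|D^k\om\|_p+C\|D\om\|_\infty\|D\phi\|_{W^{k,p}(B_4)},$$
and similarly at lower orders. By \eqref{P} and Lemma \ref{one}, the last norm is at most $C\nu^{k-1}\min(\nu,|q_z|)\|\om\|_{k,\nu}$. So $\|\om\|_{k,\nu}$ grows at a rate $o(1)$ off $\mathcal E$, and at a rate at most $\Theta^C$ on $\mathcal E$. It therefore stays below $\Theta^C/N$.

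To prove \eqref{quiet} for $l=0$, note that it holds for $\om^w$ by Lemma \ref{inert}. Next consider $\om^c$. The X-rays of $\om^a$ gain a power of $N$ unless the slope is within $N^{-1/2}$ of $\theta_1$ or $\theta_m$. By Lemma \ref{inert} and \eqref{caus}, the X-rays of $\om^c$ then gain a power of $N$ for $t\le\tau_m$, except in two cases. Either $\vt$ is near $\theta_2$ and $t\le\tau_1$, or $\vt$ is near $\theta_{m-1}$ and $t\in I_m$. Both sets have mass $O(N^{-1/3})$.

In particular $\int\|\LL\om^c\|_p\,dt\le N^{-1.1-c}$ on $[0,\tau_m]$. Lemma \ref{lin} now bounds $\om-\om^w-\om^a-\om^c$ by $N^{-1.1-c}$ in $L^p$. On $[0,T]$ use the second line of \eqref{caus} instead. The case $l=1$ follows by interpolation with \eqref{tame}, since $k$ is large and $\kappa$ is small.
\end{proof}

\subsection{Input and output}
Let $\om^\pm$ be two tame states of the station, written in the same frame. Their difference $f=\om^+-\om^-$ will satisfy
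\begin{equation}\label{diff}
\partial_tf+\{\phi^+,f\}=-\{\psi[f]+\psi^e,\om^-\},\qquad f(0)\in\R f_* .
\end{equation}
Here $\psi[f]$ is given by Lemma \ref{one}(2), so $\|D(\psi[f]-Pf)\|_p\le N^{-0.9}\|f\|_p$. The function $\psi^e$ is an external field, and its norms are taken near the support.

Let $\Phi$ be the flow of $JD\phi^+$, so that $|\Phi-x|\le N^{-1.05}$. Off $\mathcal E$, \eqref{P} gives
$$\|(DPf)\circ\Phi-DP(f\circ\Phi)\|_p\le C|q_z|N^{-1.05}\|f\|_p\le N^{-0.04}\|f\|_p .$$
On $\mathcal E$ the left side is at most $C\|f\|_p$. So $f\circ\Phi$ solves the linear equation, up to an operator whose norm has time integral at most $A^{-c}$. By \eqref{crude} this is absorbed in \eqref{two}. Lemma \ref{lin} therefore applies to $f\circ\Phi$, and in particular
\begin{equation}\label{pair}
\sup\|f\|_p/W\le B^C\big(|y^l(f)|/W_l+\sup\|D\psi^e\|_p/W\big).
\end{equation}
Against functions that are smooth at scale $1/N$, we need not distinguish $f$ from $f\circ\Phi$.

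\begin{Lemma}[Output]\label{out}
Suppose that $y_n^+=0$ and $|y_n^-|=N^{-2}$. Suppose also that $\|D\psi^e\|_p\le N^{-10}$ on $[0,T']$, where $T'\ge\tau_m$, and that $\|f\|_p\le N^{-10}$ on $[0,\tau_1]$. Then
$$\int x\otimes x\,f(t)=Q(t)\,e_{\theta_m}\otimes e_{\theta_m}+O(A^{-c}|\bar Q|).$$
Here $Q(t)=\bar Q$ for $t\ge\tau_m$, $|Q(t)|\le C|\bar Q|$, and $|\bar Q|\asymp b\,\mm_mN^{-3.1}$.
\end{Lemma}

\begin{proof}
Take $W=1$. Then $\|f\circ\Phi\|_\sharp\le CN^{-2}$. For a quadratic form $F$ we have
$$\frac d{dt}\int Ff=\int f\{\phi^+,F\}+\int\om^-\{\psi[f]+\psi^e,F\}.$$
By Lemma \ref{strict} we may replace $\om^\pm$ by $\om^a$, with an admissible total error. By \eqref{caus} and the smallness of $f$ on $I_1$, we may then keep only $\om^{\rm out}$ and $(t,\vt)\in I_m\times J_m$.

Now $\partial_\vt F$ equals $(\partial_\vt^2F)\,l_\vt$ plus a multiple of $s_\vt$. The multiple of $s_\vt$ cancels between the two terms, because $\HH$ commutes with multiplication by $s$ on functions of mean zero. What remains is the integral in $d\mm$ of
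$$-\tfrac12\,\partial_\vt^2F\,\Big[\big\langle\HH X_\vt f,X_\vt(l_\vt\om^{\rm out})\big\rangle+\big\langle\HH X_\vt\om^{\rm out},X_\vt(l_\vt f)\big\rangle\Big].$$
On $J_m^0$ the second pairing is negligible, since $\int\gamma=0$. By Lemma \ref{lin} the first is
$$(2+o(1))\,y^m(f)\,N^{-1.1}\int l\gamma\int\beta_m\HH g_m .$$
On $J_m\setminus J^0_m$ both pairings are $O(L^{1/6}bN^{-3.1})$, and \eqref{atom} applies.
\end{proof}

\begin{Lemma}[Input]\label{in}
Suppose that $|y_n^\pm|\le N^{-2}$ and $f(0)=0$. On $[0,\tau_{m/2}]$ suppose that $\|f\|_{C^1}\le N^{-1}$ and
$$\psi^e=Q(t):D^2\Gamma_{z(t)}+\psi',\qquad \|D\psi'(t)\|_p\le N^{-1/2}\big(|\bar Q|+\sup_{s\le t}\|f(s)\|_p\big).$$
Suppose finally that $|Q(t)|\le C|\bar Q|$, and that $Q(t)=\bar Q\,(\mathrm{diag}(1,0)+O(1/A))$ for $t\ge t_n$. Then $|\bar Q|\le N2^{-m/2}$.
\end{Lemma}

\begin{proof}
Suppose not. Take $l=m/2$ and $W_j=2^{j-1}$. By \eqref{pair}, $\sup\|f\|_p/W\le B^C|\bar Q|$. Call a source negligible if its $L^1_tL^p$ norm, after division by $W$, is at most $N^{-0.1-c}|\bar Q|$.

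Let $F=\int_0^tQ:D^2\Gamma_z$, and write $\om=\om^+$, $\phi=\phi^+$. By the Jacobi identity, $f'=f+\{F,\om\}$ satisfies, up to negligible terms,
$$\partial_tf'+\{\phi,f'\}+\{\psi[f'],\om\}=\big\{P\{F,\om\}-\{F,P\om\},\,\om\big\}.$$
We have $X_\vt\{F,\om\}=\partial_sX_\vt(\om\,\partial_\vt F)$. So by \eqref{quiet}, \eqref{small} and \eqref{caus}, the right side may be replaced by
\begin{equation}\label{src}
-\LL\{F,\om^{\rm in}\}-\big\{\{F,P\om^{\rm in}\},\om^w\big\}.
\end{equation}

By Proposition \ref{clock}(3), $\|\{F,\om^{\rm in}\}-\sigma f_*\|_\sharp=o(\sigma)$, where
$$\sigma=N^{-0.1}\bar Q\,\mm_0\int\gamma(l)\,\partial_1^3\Gamma_i(l,1)\,dl .$$
The integral is nonzero because $\partial_1^4\Gamma_i(0,1)\ne0$.

Up to a negligible term, the second part of \eqref{src} has the form of $\LL$, with profile $\partial_s\HH X_\vt\om^{\rm in}$ and with the factor $\partial_\vt F$ inserted. This profile is $O(A^{-c}N^{-0.1})$ on $J_1^0$ and off $J_1$. On $J_1$ its $L^p$ norm is $O(b^{1/p}N^{-0.1})$. The factor is $O(\mm_0\bar Q)$ on $I_1$. By Lemma \ref{lin}, the time integral of this part is $o(\sigma)$ in $\|\cdot\|_\sharp$.

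Thus $f'\circ\Phi-\sigma f_*$ solves the equation of Lemma \ref{lin} with seed $-\sigma$ and source $o(\sigma)$. By \eqref{two}, $|\sigma|\le\Theta^C(1+|\bar Q|)2^{-m/2}$. Since $|\sigma|\ge N^{-0.2}|\bar Q|$, this is a contradiction.
\end{proof}

\section{Non-uniqueness}

\subsection{A comparison lemma}
Let $\rho^\pm$ be tame solutions built from the same design, with $\rho^+$ faithful. Then $\psi=u^+-u^-$ solves
$$\dv(UD\psi)=\rho^+-\rho^-,\qquad U=\tfrac12\cof(D^2u^++D^2u^-).$$
We call $\|\psi\|_U=(\int U(D\psi))^{1/2}$ the energy. Write $\psi=\sum\psi^j$, where $\psi^j$ is generated by block $j$. We say that a generation \emph{agrees} if its curves and frames for $\rho^+$ and $\rho^-$ differ by at most $\e^c$.

In a gap of such a generation, $U$ is almost constant. So the hole-filling argument gives:
\begin{equation}\label{gap}
\begin{gathered}
\text{a field with no sources on one side of a gap has, on that side,}\\
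\text{at most $\e^c$ times its energy in the gap.}
\end{gathered}
\end{equation}

\begin{Lemma}\label{comp}
Suppose $\rho^\pm$ contain the generations up to $n$, and possibly more. In each of the following cases, $\|\psi\|_U\le\e_{n+1}^{3/2}$ on $[0,T']$, and the generations up to $n+1$ agree on $[0,T']$.
\begin{enumerate}
\item The seeds of $S_1,\dots,S_{n-1}$ are equal, and $T'=t_{n-1}$.
\item The outputs of $S_1,\dots,S_{n-1}$ are equal, and $T'=T$.
\item The seeds of $S_1,\dots,S_{n-2}$ are equal, and $T'$ is the time $\tau_{m/2}$ of $S_{n-1}$.
\end{enumerate}
In case (2), if there are no further generations, then $\rho^+=\rho^-$.
\end{Lemma}

\begin{proof}
By induction we may assume that the generations up to $n$ agree. In case (3) they agree on $[0,t_{n-2}]$, by case (1). Let $f_j$ be the difference in block $j$, written in the frame of $\rho^+$.

Apply \eqref{tr} after cutting off in the two adjacent gaps. This gives $\|\psi^j\|_U\le Cr_j^2\|f_j\|_{H^{-1/2}}$. The flow is uniformly bi-Lipschitz in the frame of the block. So the transport equation and \eqref{tr} give
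\begin{equation}\label{gron}
\|\psi^j(t)\|_U\le C\int_0^t\|\om_j^-\|_{C^2}\,\|\psi\|_{U,j}\,ds\qquad\text{if }f_j(0)=0,
\end{equation}
where $\|\psi\|_{U,j}$ is the energy from gap $j$ to gap $j+1$.

Treat the layers of one generation as a group, and each station as a group. We claim that the energy generated by a group is at most $e^{CL^2}$ times the largest energy it receives.

For layers this follows from \eqref{gron} and Gronwall's inequality, since $\sum\|\om_j\|_{C^2}\le CL^2$. The same argument applies to a station $S_i$ with equal seeds up to time $t_i$, because $t_iN_i^2\le1$.

For the other stations we use \eqref{diff}. By Lemma \ref{nest} and \eqref{gap}, the field of the station itself is $\psi[f]$ up to a relative error $\e^c$. Interior estimates convert energy to $W^{1,p}$ norms at a cost $e^{CL^2}$. In case (2), apply \eqref{pair} with $W=1$.

In case (3), work up to the time $\tau_m$ of $S_{n-1}$. Use the weight $W_j=\max(1,2^{j-m/2})$ for all groups. This is allowed because $W$ is nondecreasing and the estimates for the other groups involve only the past. It produces an extra term $B^C2^{-m/2}\le\e_{n+1}^2$.

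By \eqref{gap}, two groups are coupled with a factor $\e^c$, where $\e$ belongs to the later one. So the coupling can be absorbed. The blocks beyond generation $n$ generate energy at most $C\sum r_j^2\le\e_{n+1}^2$. This needs no agreement, because $U\ge\frac12\cof D^2u^\pm$. We obtain the bound for $\psi$, and $\psi=0$ in case (2) if there are no such blocks.

Now look in the first gap of generation $n+1$. By Lemma \ref{nest}, the entering Hessians differ by at most $\e_{n+1}^c$. So do the entering frames and curves, and \eqref{stab} completes the induction.
\end{proof}

\subsection{From one station to the next}

\begin{Lemma}\label{obs}
Let $\rho^\pm$ be tame and faithful and contain $S_{n+1}$. Suppose that the seeds of $S_1,\dots,S_n$ are equal, and that $y_i^+=0$ and $|y_i^-|\le N_i^{-2}$ for all $i$. Then $|y_{n+1}^-|<N_{n+1}^{-2}$.
\end{Lemma}

\begin{proof}
Suppose equality holds. Primes refer to $S_{n+1}$, and $f'$ is the difference there. We work up to the time $\tau_{m/2}$ of $S_n$.

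By Lemma \ref{comp}(3), the generations up to $n+2$ agree on this interval. The same lemma, one generation later, gives $\|\psi\|_U\le\e_{n+3}$ up to time $\tau'_{m'/2}>t_{n+1}$. So the times before $t_{n+1}$ and the blocks inside $S_{n+1}$ are negligible in what follows.

By Lemma \ref{nest}, the external field on $S_{n+1}$ is $O(\e_{n+2}^c)$. Hence Lemma \ref{out} applies to $f'$, and $\sup\|f'\|_p\le N'^{-2+o(1)}$. Let $Q(t)$ be half the second moment of $f'$, written in the coordinates of $S_n$. By Proposition \ref{clock}(4), \eqref{small} and Step 4 of Section 3, it satisfies the hypotheses of Lemma \ref{in}, with
\begin{equation}\label{Qlow}
|\bar Q|=(r'/r)^4N'^{-2.1+o(1)}\ge\exp(-CL_{n+2}^{33}).
\end{equation}
Here $r$ and $r'$ are the scales of the two stations. Since $m=L_{n+3}$, Lemma \ref{in} contradicts \eqref{Qlow} once we show that the external field on $S_n$ has the required form.

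We use the following estimate. For an odd vector field $F$, let $[F]_\varrho$ be $\varrho^3$ times its $L^2$ or $L^p$ mean on $\{\varrho<|x|<2\varrho\}$. The Calder\'on-Zygmund inequality and the expansion of the kernel give, for dyadic $\varrho$,
\begin{equation}\label{CZ}
[D\Delta^{-1}\dv F]_\varrho\le C\sum_{\varrho/4\le\varrho'\le4\varrho}[F]_{\varrho'}+C\int|x||F| .
\end{equation}
We apply this with $F=ED\psi$, where $E=U-I$ in normalized coordinates for the form that leaves $S_n$. The local term is absorbed when $|E|=o(1)$. The integral is bounded by $\sup[D\psi]_\varrho$ times the sum of the dyadic means of $E$. There are only $L_n^C$ dyadic scales between the gap outside $S_n$ and $S_{n+1}$.

\emph{The layers between the stations.} Take $r'$ as the unit of length, and first set $E=0$ outside the gap just inside $S_n$. Let $\Xi,\varkappa$ be as in \eqref{Xi} for generation $n+2$. By \eqref{thin} and Lemma \ref{one}, the $L^2$ mean of $E$ at radius $\varrho\ge1$ is at most $\varkappa^c+N'^{-0.9}/\varrho$.

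By \eqref{CZ}, a source of energy $e$ in $B_{\varrho_1}$, $\varrho_1\ge1$, thus generates energy at most $Ce\varrho_1^2/\varrho^2$ outside $B_\varrho$. Its far field is the quadrupole given by its second moment. The error in $[\,\cdot\,]_\varrho$ is at most
\begin{equation}\label{far}
Ce\varrho_1^2\big(\varkappa^c+N'^{-0.9}/\varrho_1+(\varrho_1/\varrho)^c\big).
\end{equation}

Let $e_j$ be the largest energy that the annulus \eqref{thin} of layer $j$ receives from the other blocks. By \eqref{gron}, with a cutoff in this annulus for the received field, the layer generates energy at most $\Xi^Ce_j$.

Its second moment is much smaller. To see this, use the frame $\hat M_{n+1}$. Let $\tilde u$ be $u^+$ minus its quadratic part in the gap, and let $F$ be a quadratic form. Then
$$\Big|\frac d{dt}\int Ff_j\Big|=\Big|\int f_j\{\tilde u,F\}+\int\om_j^-\{\psi,F\}\Big|\le\varkappa^cR_j^2e_j .$$
In the first integral we used the small $L^2$ mean of $D^2\tilde u$. In the second we used the small area of the layer.

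Combining this with \eqref{far} and \eqref{gap}, we get
$$R_j^2e_j\le\Xi^C\sup\|f'\|_p+\varkappa^c\sum_iR_i^2e_i .$$
So all the layers together contribute at most $\varkappa^c\sup\|f'\|_p$ to the far field.

Let $R^2$ and $R'^2$ be the values of $|q_z|$ seen by $S_n$ and $S_{n+1}$. Then $R'\le N'^{1/2+o(1)}R$ by Proposition \ref{clock}(4). Apply \eqref{far} to $f'$ with $\varrho_1=CR'$. In the gap, the field is the quadrupole of $f'$ with an error at most $N'^{-2.4+o(1)}R$. In the units of $S_n$ this error is at most $N'^{-1/4}R|\bar Q|$.

\emph{The station $S_n$.} Now take $r$ as the unit and restore $E$ up to the gap outside $S_n$. In normalized coordinates $S_n$ lies in $\{|x|\asymp R\}$, because $|z|\le C$. By Lemma \ref{one} and interior estimates, the $L^p$ means of the restored part of $E$ are at most $N^{-0.9}R^{-2/p}$.

The quadrupole has strength at most $CR^2|\bar Q|$. Use \eqref{CZ} in $L^p$ on $\{|x|\asymp R\}$. Returning to the frame of $S_n$ multiplies gradients by at most $R$. So the field differs from $Q:D^2\Gamma_z$ in $W^{1,p}$ by at most
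$$L^CR^{2/p-2}\big(N^{-0.9}R^{2-2/p}+N'^{-1/4}R\big)|\bar Q|\le N^{-0.8}|\bar Q| .$$

We have left out two kinds of fields. These are the fields that go outward across the gap outside $S_n$ and return, and those that go inward across the gap inside $S_n$ and return. By \eqref{gap} and the group estimates in Lemma \ref{comp}, they are bounded by $\e_{n+1}^c(|\bar Q|+\sup_{s\le t}\|f\|_p)$. So Lemma \ref{in} applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{Step 1}
We construct tame faithful solutions $\rho^{(n)}$ with generations $0,\dots,n$ and all outputs zero. For $n\le1$ there are only layers, and Section 2 applies.

Given $\rho^{(n)}$, design generation $n+1$ from the curve at its center. Add to $\rho^{(n)}$ the layers given by the model, and the station $S_n$ frozen at its initial value with $\sigma_n=0$. The result solves \eqref{SG} with a source supported in the blocks. The source has size $N^{-1.1+o(1)}$ in $S_n$ and $\e_{n+1}^c$ in the new layers. In the old blocks it has size $\e_{n+1}^{2-o(1)}$.

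For $\varsigma\in[0,1]$, multiply this source by $1-\varsigma$. We look for seeds that give a tame solution whose outputs are $1-\varsigma$ times those of the approximate solution. There is one for $\varsigma=0$.

The proof of Lemma \ref{comp}(2) allows a source of this size in the old blocks. Comparison with $\rho^{(0)},\dots,\rho^{(n)}$ therefore shows that every such solution is faithful. By Lemma \ref{strict} it is strictly tame. Hence the solutions for nearby seeds and nearby $\varsigma$ exist on $[0,T]$ and are tame.

By the last assertion of Lemma \ref{comp}, the map from seeds to outputs is locally injective. A continuous injective map has nonzero local degree, so the set of admissible $\varsigma$ is open. It is closed by the uniform bounds. At $\varsigma=1$ we obtain $\rho^{(n+1)}$.

\subsubsection{Step 2}
Let $\rho^+=\rho^{(n+1)}$. Let $\rho^\sigma$ be the solution obtained by adding $\sigma\ge0$ to the seed of the last station $S_n$. Let $[0,\sigma^*]$ be the largest interval on which $\rho^\sigma$ is tame and $|y_i|\le N_i^{-2}$ for all $i$. It is bounded by \eqref{tame}.

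On this interval $\rho^\sigma$ is faithful by Lemma \ref{comp}(1), and so strictly tame by Lemma \ref{strict}. Hence at $\sigma^*$ we must have $|y_i|=N_i^{-2}$ for some $i$. Lemma \ref{obs} excludes every $i\ge2$. Thus $|y_1|$ takes every value in $[0,N_1^{-2}]$ as $\sigma$ ranges over $[0,\sigma^*]$.

\subsubsection{Step 3}
Fix $a\in[0,N_1^{-2}]$. For each $n$, let $\rho_{n,a}$ be a solution from Step 2 with $|y_1|=a$.

The blocks of generation $i$ have amplitude at most $CL_i^{-10}$ and Lipschitz constant at most $\exp(CL_i^{33})$. Therefore
$$w_{\rho_{n,a}(t)}(r)\le C\sup_i\min\big(L_i^{-10},\,r\exp(CL_i^{33})\big)\le C|\log r|^{-1/4}.$$
Also $|\rho_{n,a}-1|\le\e_*$ if $L_0$ is large. By the equation, the family is equicontinuous in time as well.

Pass to a subsequence along which $\rho^{(n+1)}(0)$ converges uniformly to some $\rho_0$. The initial value of $\rho_{n,a}$ differs from $\rho^{(n+1)}(0)$ only in $S_n$. So it converges to the same $\rho_0$ for every $a$.

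Along a further subsequence, $\rho_{n,a}$ converges uniformly to some $\rho_a$. The convex potentials and their gradients converge too. So $\rho_a$ is a weak solution of \eqref{SG} with initial value $\rho_0$, and it satisfies \eqref{mod}. Since $y_1$ is a fixed linear functional of the density at a fixed time, $|y_1(\rho_a)|=a$. The solutions $\rho_a$ are therefore pairwise distinct. \qed

\end{document}
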